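\documentclass{amsart}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\les}{\lesssim}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\arsinh}{\operatorname{arsinh}}

\title[Blowup of the Landau equation for bosons]{Finite time blowup of the inhomogeneous Landau equation for bosons with very soft and Coulomb potentials}
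\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spatially inhomogeneous Landau equation with Bose--Einstein statistics and very soft potentials, including the Coulomb potential. It conserves mass, momentum and energy and satisfies an $H$-theorem. On the three-dimensional torus, we prove that every smooth solution whose mass exceeds the critical Bose--Einstein mass blows up in finite time. We assume neither symmetry nor closeness to a profile, and the threshold is sharp. For the Coulomb potential and data with a Gaussian lower bound, the distribution function itself becomes unbounded. In the whole space, we prove blowup for an explicit open set of data, which contains all large multiples of any nonzero, nonnegative datum in $C_c^\infty$. The main step is a positive lower bound for the entropy dissipation of every function with supercritical mass.
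\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Landau equation is the basic kinetic model of Coulomb collisions, and it is not known whether its smooth solutions can break down in finite time \cite{Sil}. With the statistics of the particles taken into account \cite{Dan,Lem}, it reads
\begin{equation}\label{eq:L}
\begin{aligned}
&\pa_t f+v\cdot\na_x f=Q_\e(f)=\na_v\cdot\int_{\R^3}a(v-v_*)\big(g_*\na f-g\na f_*\big)\,dv_*,\\
&g=f(1+\e f),\qquad a(z)=|z|^{\g}\big(|z|^2I-z\otimes z\big).
\end{aligned}
\end{equation}
Here $f(t,x,v)\ge0$, $v\in\R^3$, and $x\in\Omega$, where $\Omega$ is $\R^3$ or the unit torus $\T^3$. A star denotes evaluation at $v_*$. The Coulomb potential is $\g=-3$. The parameter $\e$ is zero for classical particles, negative for fermions and positive for bosons.

The regularity of \eqref{eq:L} is decided by a competition between a nonlocal diffusion and a reaction term, which equals $8\pi f^2(1+\e f)$ when $\g=-3$. For the Coulomb potential, large solutions are known to stay smooth in two cases. Guillen--Silvestre \cite{GS} treated $\e=0$ in the spatially homogeneous setting, and Golding--Henderson \cite{GH2} treated $\e<0$ in the inhomogeneous setting. In the opposite direction, Chen \cite{Chen} multiplied the reaction term of the classical homogeneous equation by a constant slightly larger than $1$ and constructed nearly self-similar blowup for $\g\in[-3,-2)$. That modification destroys the conservation laws and the $H$-theorem. Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} then constructed singularities for the classical inhomogeneous equation, but only for very hard potentials $\g\in(\sqrt3,2]$.

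This leaves the question of whether a physically derived Landau equation with the Coulomb kernel, and with all of its structure intact, can blow up. We show that it does for every $\e>0$, and for all data above an explicit threshold.

Let $\g\in[-3,-2]$, $\e>0$, and let $f_0\ge0$ be a nonzero Schwartz function on $\Omega\times\R^3$. There is a unique nonnegative Schwartz solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\|\ang v^4f(t)\|_{H^{10}_{x,v}}\to\infty$ as $t\to T_*$, where $\ang v=(1+|v|^2)^{1/2}$. See Proposition \ref{prop:lwp}. Denote
\begin{equation}\label{eq:ME}
M=\iint f_0,\qquad \bar v=\frac1M\iint vf_0,\qquad E=\iint|v-\bar v|^2f_0,\qquad
\kappa_0=\zeta(\tfrac32)\Big(\frac{2\pi}{3\zeta(\frac52)}\Big)^{3/5},
\end{equation}
where $\zeta$ is the Riemann zeta function. The following is our main theorem.

\begin{thm}\label{thm:torus}
Let $\Omega=\T^3$, $\g\in[-3,-2]$ and $\e>0$. Suppose that for some $\delta>0$
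\begin{equation}\label{eq:super}
M\ge(1+\delta)\,\kappa_0\,\e^{-2/5}E^{3/5}.
\end{equation}
Then the solution of \eqref{eq:L} blows up in finite time, and
\[
T_*\le C_\delta\,\e^{-\g/3}M^{-1-\g/3},
\]
where $C_\delta$ depends only on $\delta$ and $\g$. If in addition $f_0\ge c_0e^{-\mu_0\ang v^2}$ for some $c_0,\mu_0>0$, then
\[
\limsup_{t\to T_*}\|\ang v^4f(t)\|_{L^\infty}=\infty,\qquad\text{and}\qquad
\limsup_{t\to T_*}\|f(t)\|_{L^\infty}=\infty\quad\text{if }\g=-3.
\]
\end{thm}

The threshold is sharp: whenever $0<M<\kappa_0\e^{-2/5}E^{3/5}$, there is a smooth steady state with mass $M$ and energy $E$. For the Coulomb potential, the bound $T_*\le C_\delta\e$ depends on the datum only through $\delta$. Data independent of $x$ are allowed, so the theorem also gives blowup for the homogeneous equation without radial symmetry. Moreover, the breakdown cannot be avoided by passing to $L^1$ solutions that obey the conservation laws and the entropy inequality. See Remark \ref{rem:weak}.

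In the whole space the gas disperses, and we need its spatial moments as well. Denote
\[
\bar x=\frac1M\iint xf_0,\quad X=\iint|x-\bar x|^2f_0,\quad J=\iint(x-\bar x)\cdot(v-\bar v)f_0,\quad \Delta=\sqrt{EX-J^2}>0,
\]
and $\kappa_1=\frac{\sqrt{15}}4\pi^{-2/3}\kappa_0^{-5/6}$. Numerically, $\kappa_0\approx3.41$ and $\kappa_1\approx0.162$.

\begin{thm}\label{thm:space}
Let $\Omega=\R^3$, $\g\in[-3,-2]$ and $\e>0$. Suppose that for some $\delta>0$
\begin{equation}\label{eq:super2}
(1+\delta)\,\Delta\le\kappa_1\,\e^{1/3}M^{4/3}.
\end{equation}
Then $T_*<\infty$. If $\g=-3$, then $T_*\le C_\delta\,\e$.
\end{thm}

Every nonzero datum satisfies \eqref{eq:super} or \eqref{eq:super2} after multiplication by a large constant. These conditions involve only moments, so the blowup persists under small perturbations of the datum.

We do not settle the classical case $\e=0$. Our data satisfy $\e\|f_0\|_{L^\infty}\gtrsim1$, and the mechanism relies on the Bose statistics. We also do not identify a blowup profile, and we do not claim that $\kappa_1$ is optimal.

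Both theorems follow from a coercive estimate that involves neither $t$ nor $x$. We state it for $\e=1$. For a function $f\ge0$ of $v\in\R^3$, let
\begin{equation}\label{eq:nota}
\rho=\int f\,dv,\qquad e=\int|v|^2f\,dv,\qquad g=f(1+f),\qquad w=\arsinh\sqrt f .
\end{equation}
Let $\cA$ be the class of such $f$ with $\rho+e<\infty$ and $w\in H^1_{loc}(\R^3)$. The entropy dissipation of $f\in\cA$ is
\begin{equation}\label{eq:D}
D(f)=2\iint|z|^\g\,\big|z\times\big(\sqrt{g_*}\,\na w-\sqrt g\,\na w_*\big)\big|^2\,dv\,dv_*\in[0,\infty],\qquad z=v-v_* .
\end{equation}

\begin{thm}\label{thm:coer}
Let $\g\in[-3,0]$ and $\delta>0$. There is $c_\delta>0$ such that every $f\in\cA$ with $\rho\ge(1+\delta)\kappa_0e^{3/5}$ satisfies
\[
D(f)\ge c_\delta\,\rho^{\,2+\g/3}.
\]
\end{thm}

Supercritical functions can approach a Bose--Einstein distribution with a Dirac mass in the weak topology. Theorem \ref{thm:coer} says that their dissipation does not tend to zero when they do. The constant $c_\delta$ comes from a compactness argument and is not explicit.

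\subsection{Related works and comments on the model}

\subsubsection{Singularities in classical collisional equations}
The singularities in \cite{BCGJVY} are lifted from implosions of the compressible Euler equations, and $f$ stays bounded. The same strategy gives blowup for the cutoff Boltzmann equation with very hard potentials \cite{JSWZZ}. For the Coulomb potential there are obstructions to this scenario \cite{GH1,GHS}, and several self-similar scenarios are excluded in \cite{BGS}. Hydrodynamic singularities of homoenergetic solutions, which have infinite total mass, were obtained in \cite{CGN}. The solutions in this paper have finite mass and energy, and we do not perturb around any profile.

\subsubsection{Bose--Einstein condensation}
For $\e>0$, equation \eqref{eq:L} is the grazing analogue of the Boltzmann--Nordheim equation. With $\g=-3$, this collision operator is used to describe the gravitational condensation of light dark matter, where simulations show condensation in finite time \cite{LPT}.

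The closest rigorous results concern the Nordheim equation for hard spheres. Escobedo--Vel\'azquez \cite{EV1,EV2} and Lu \cite{Lu} proved blowup and condensation in finite time, and \cite{EV2} covers supercritical data. These works assume that $f$ is independent of $x$ and radial in $v$. For Fokker--Planck models of bosons in a fixed heat bath, see \cite{Tos,CHR,Hopf}. To our knowledge, blowup was not known for \eqref{eq:L} with $\e>0$, even for homogeneous radial solutions, nor for any spatially inhomogeneous equation with bosonic binary collisions.

\subsubsection{Entropy dissipation estimates}
For $\e=0$ and $\g=0$, the dissipation can be expanded in terms of the second moments and the Fisher information of $f$, as in Desvillettes--Villani \cite{DV}. Lower bounds for the Coulomb potential are due to Desvillettes \cite{Des}, and to Alonso--Bagland--Desvillettes--Lods \cite{ABDL} for fermions. These bounds use the entropy or the Pauli principle to exclude concentration. The Bose entropy gives no such control, so we have to extract it from the dissipation.

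\subsection{Main ideas of the proof}

\subsubsection{The dissipation excludes concentration}
On a ball of velocities we bound $|z|^\g$ from below and expand the square in \eqref{eq:D}, following \cite{DV}. This controls $\na w$ in a metric determined by the covariance matrix $G$ of the measure $g\,dv$. We have no bounds on $G$. However, for a set $Y$ on which $f\ge K$, we obtain
\[
(\det G)^{1/3}|Y|^{1/3}(\log K)^2\les\rho^2+D(f),\qquad
\Big(\int_Yf\Big)^2\les(\det G)^{1/3}|Y|^{1/3}.
\]
The first bound is an anisotropic Sobolev inequality. The second compares $\int f$ with $\int f^2|v|^2$, as in Toscani's argument \cite{Tos}, but in an affine invariant form. The unknown quantities $\det G$ and $|Y|$ cancel, so bounded dissipation implies uniform integrability. A sequence with vanishing dissipation then converges in $L^1$ to a Bose--Einstein distribution with no Dirac mass, whose mass cannot be supercritical.

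\subsubsection{The entropy budget}
The critical mass is a concave function of the energy. Hence a solution that is supercritical in total is supercritical on a substantial set of points $x$ at every time, however the transport rearranges it. The entropy then grows at a fixed rate, although it is bounded by the energy. In $\R^3$ the rate decays like $t^{-(3+\g)}$, which fails to be integrable precisely when $\g\le-2$. The same rate governs the classical equation near vacuum \cite{CL,Li}.

\vspace{0.1in}
\noindent{\bf Organization of the paper.}
Section \ref{sec:entropy} describes the entropy structure and the steady states. We prove the coercive estimate in Section \ref{sec:coer} and finite time blowup in Section \ref{sec:blowup}. In Section \ref{sec:Linf}, we show that the $L^\infty$ norm blows up. The local theory is given in the Appendix.

\section{The entropy structure and the steady states}\label{sec:entropy}

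Replacing $f$ by $\e f$ turns \eqref{eq:L} into
\begin{equation}\label{eq:L1}
\pa_tf+v\cdot\na_xf=\nu Q_1(f),\qquad \nu=\e^{-1},
\end{equation}
and multiplies $M$, $E$ and $\Delta$ by $\e$. From now on we work with \eqref{eq:L1} and the notation \eqref{eq:nota}. By a translation and a Galilean transformation we assume $\bar v=0$, and also $\bar x=0$ if $\Omega=\R^3$. We write $B_R$ for the ball of radius $R$ centered at the origin.

\subsection{Conservation laws and the $H$-theorem}
Symmetrizing in $(v,v_*)$ gives
\[
\int Q_1(f)\varphi\,dv=-\frac12\iint a(z)\big(g_*\na f-g\na f_*\big)\cdot(\na\varphi-\na\varphi_*)\,dv\,dv_* .
\]
Since $a(z)z=0$, this vanishes for $\varphi=1,v_i,|v|^2$. Thus the mass, the momentum and the energy are conserved. If $\Omega=\R^3$, then $\iint|x-tv|^2f$ and $\iint(x-tv)\cdot v\,f$ are conserved as well.

The Bose entropy is
\[
S(t)=\iint s(f)\,dv\,dx,\qquad s(f)=(1+f)\log(1+f)-f\log f .
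\]
Maximizing $s(f)-\lambda f$ over $f\ge0$, we get
\begin{equation}\label{eq:legendre}
0\le s(f)\le\lambda f-\log(1-e^{-\lambda})\qquad\text{for all }\lambda>0 .
\end{equation}

\begin{lem}\label{lem:H}
A nonnegative Schwartz solution of \eqref{eq:L1} satisfies $f(t,x,\cdot)\in\cA$ and
\begin{equation}\label{eq:H}
S(t)=S(0)+\nu\int_0^t\int_\Omega D(f(\tau,x,\cdot))\,dx\,d\tau .
\end{equation}
\end{lem}

\begin{proof}
Since $f\ge0$, Taylor's formula gives
\[
|\na_vf(v)|^2\les f(v)\sup_{|v'-v|\le1}\big(f+|\na_v^2f|\big)(v').
\]
Hence $w$ is Lipschitz in $v$ and $\na w$ decays rapidly. Moreover $2\na w=\na f/\sqrt g$ on $\{f>0\}$, and $\na w=0$ a.e.\ on $\{f=0\}$. For $\eta>0$, let $s_\eta(f)=\int_0^f\log\frac{1+r+\eta}{r+\eta}\,dr$ and $g_\eta=(f+\eta)(1+f+\eta)$. Then
\[
\frac d{dt}\iint s_\eta(f)=\nu\iiint a(z)\big(g_*\na f-g\na f_*\big)\cdot\frac{\na f}{g_\eta}\,dv_*\,dv\,dx .
\]
The integrand is dominated by $|a(z)|\,(4g_*|\na w|^2+|\na f||\na f_*|)$. As $\eta\to0$, it converges a.e.\ to
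\[
4\,a(z)\big(\sqrt{g_*}\na w-\sqrt g\na w_*\big)\cdot\sqrt{g_*}\na w .
\]
We integrate in time, let $\eta\to0$, symmetrize, and use $a(z)\xi\cdot\xi=|z|^\g|z\times\xi|^2$.
\end{proof}

\subsection{Steady states and the critical mass}
The Bose--Einstein distributions are
\begin{equation}\label{eq:BE}
f(v)=\Big(\exp\Big(\frac{|v-u|^2}{2\theta}+\mu\Big)-1\Big)^{-1},\qquad u\in\R^3,\quad\theta>0,\quad\mu\ge0 .
\end{equation}
With $L_k(\mu)=\sum_{n\ge1}n^{-k}e^{-n\mu}$, they satisfy
\[
\rho=(2\pi\theta)^{3/2}L_{3/2},\qquad e_u:=\int|v-u|^2f\,dv=3\theta(2\pi\theta)^{3/2}L_{5/2}.
\]
Therefore $\rho\,e_u^{-3/5}=(2\pi/3)^{3/5}L_{3/2}L_{5/2}^{-3/5}$. Since $L_k'=-L_{k-1}$ and $L_{3/2}^2\le L_{1/2}L_{5/2}$, this ratio decreases from $\kappa_0$ to $0$ as $\mu$ goes from $0$ to $\infty$. In particular, each subcritical pair $(M,E)$ is attained by a smooth steady state with $\mu>0$. This is the sharpness asserted after Theorem \ref{thm:torus}.

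\begin{lem}\label{lem:steady}
Suppose that $f\in\cA$ is nonzero and that
\begin{equation}\label{eq:zero}
z\times\big(\sqrt{g_*}\,\na w-\sqrt g\,\na w_*\big)=0\qquad\text{for a.e. }(v,v_*).
\end{equation}
Then $f$ has the form \eqref{eq:BE}, and $\rho\le\kappa_0e^{3/5}$.
\end{lem}

\begin{proof}
On $Y=\{f>0\}$ define $p=2\na w/\sqrt g$. Then $(v-v_*)\times(p-p_*)=0$ a.e.\ in $Y\times Y$. By Fubini's theorem there are distinct $v_1,v_2\in Y$ such that this relation holds for $(v_1,v_2)$, and for $(v,v_1)$ and $(v,v_2)$ for a.e.\ $v\in Y$. Choose $\beta\in\R$ and $b\in\R^3$ so that $\tilde p=p+\beta v-b$ vanishes at $v_1$ and $v_2$. For a.e.\ $v\in Y$, the vector $\tilde p(v)$ is parallel to both $v-v_1$ and $v-v_2$, so it is zero. Since $\na w=0$ a.e.\ outside $Y$, we obtain $2\na w=\sqrt g\,(b-\beta v)$ a.e.\ in $\R^3$.

Now $\sqrt g=\sinh w\cosh w$, so $\varphi=\tanh w\in H^1_{loc}$ solves $2\na\varphi=(b-\beta v)\varphi$. It follows that
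\[
\frac f{1+f}=\varphi^2=C\exp\Big(b\cdot v-\frac{\beta|v|^2}2\Big),\qquad C>0 .
\]
The left side is integrable and at most $1$. This forces $\beta>0$ and gives \eqref{eq:BE} with $\mu\ge0$. Finally $\rho\le\kappa_0e_u^{3/5}\le\kappa_0e^{3/5}$.
\end{proof}

\section{Coercive estimate above the critical mass}\label{sec:coer}

In this section $\g\in[-3,0]$ and all functions depend only on $v$. We first establish the following estimates.

\begin{prop}\label{prop:conc}
Let $f\in\cA$ with $\int f=1$ and $D=D(f)<\infty$. Let $R\ge1$ and $K\ge3$. Then
\begin{equation}\label{eq:conc}
\int_{B_R\cap\{f\ge K\}}f\,dv\le\frac{C_R\,(1+D)^{1/2}}{\log K}.
\end{equation}
If moreover $\int_{B_R\cap\{f<K\}}f\,dv\ge\frac12$, then
\begin{equation}\label{eq:H1}
\int_{B_R}|\na w|^2\,dv\le C_{R,K}\,(1+D).
\end{equation}
\end{prop}

The proof occupies Sections \ref{sec:quad}--\ref{sec:noconc}. Since $g$ need not be locally integrable, we fix a truncation level $N>K$ and write
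\[
\one_N=\one_{\{f<N\}},\qquad f^N=\min(f,N),\qquad Y=B_R\cap\{K\le f<N\}.
\]
No constant below depends on $N$. By the chain rule,
\begin{equation}\label{eq:chain}
\one_N\sqrt g\,\na w=\tfrac12\na f^N .
\end{equation}

\subsection{Reduction to a quadratic form}\label{sec:quad}
Choose smooth cutoffs $0\le\psi,\chi\le1$, where $\psi=1$ on $B_R$ and is supported in $B_{2R}$, and $\chi=1$ on $B_{6R}$ and is supported in $B_{7R}$. On the support of $\chi\psi_*$ we have $|z|^\g\ge(9R)^\g$. We insert the factor $(\chi\one_N)(\psi\one_N)_*\le1$ in \eqref{eq:D}, expand the square, and discard the term containing $|z\times\na w_*|^2$. By \eqref{eq:chain},
\[
\iint(\chi\one_N)(\psi\one_Ng)_*\,|z\times\na w|^2
\le\frac{(9R)^{-\g}}2D+\frac12\iint\chi\psi_*\,(z\times\na f^N)\cdot(z\times\na f^N_*).
\]
After one integration by parts in $v$ and one in $v_*$, the last integral equals
\[
\iint f^Nf^N_*\,\pa_{v_i}\pa_{v_{*j}}\big(\chi\psi_*(|z|^2\delta_{ij}-z_iz_j)\big)\,dv\,dv_* .
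\]
This is at most $C_R$, because $\int f^N\le1$.

Next we compute the integral in $v_*$ on the left side. Denote
\[
m=\int\psi\one_Ng,\qquad u=\frac1m\int\psi\one_Ng\,v,\qquad G=\int\psi\one_Ng\,(v-u)\otimes(v-u).
\]
We may assume $m>0$, since otherwise $|Y|=0$ and the hypothesis of \eqref{eq:H1} fails. Then $|u|\le2R$ and $G$ is positive definite. Use coordinates in which $G$ is diagonal, with eigenvalues $\lambda_1\ge\lambda_2\ge\lambda_3>0$, and put $\Lambda_j=\tr G-\lambda_j$. Writing $z=(v-u)-(v_*-u)$, we find for $\xi\in\R^3$
\[
\int(\psi\one_Ng)_*\,|z\times\xi|^2\,dv_*=m\,|(v-u)\times\xi|^2+\sum_j\Lambda_j\xi_j^2 .
\]
We have therefore proved
\begin{equation}\label{eq:quad}
\int_{B_{6R}}\one_N\Big(m\,|(v-u)\times\na w|^2+\sum_j\Lambda_j|\pa_jw|^2\Big)dv\le C_R(1+D).
\end{equation}
Since $\Lambda_1\ge\lambda_2$ and $\Lambda_2,\Lambda_3\ge\lambda_1$, and since $|v-u|\le4R$ on the support of $\psi$, we also have
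\begin{equation}\label{eq:Lambda}
\Lambda_1\Lambda_2\Lambda_3\ge\det G,\qquad \lambda_3\le\Lambda_j\le\tr G\le16R^2m .
\end{equation}

\subsection{Localization}
We want to apply the Sobolev inequality to
\[
W=\big(\arsinh\sqrt{f^N}-\arsinh1\big)_+,\qquad \na W=\one_{\{1<f<N\}}\na w .
\]
A cutoff produces an error of size $\max_j\Lambda_j$, which we cannot bound. We control this error with the angular term in \eqref{eq:quad}, by placing the cutoff on suitable spheres around $u$.

Let $\cG$ be the set of radii $r\in[3R,4R]$ such that $\{f>1\}$ occupies at most half of the sphere $\Sigma_r=\{|v-u|=r\}$. Since $|\{f>1\}|\le1$, the other radii in $[3R,4R]$ have measure at most $(18\pi R^2)^{-1}$. Thus $|\cG|\ge R/2$. Define the Lipschitz function
\[
\phi(v)=\frac{\big|\cG\cap[\,|v-u|,\infty)\big|}{|\cG|}.
\]
It equals $1$ on $B_R$, vanishes outside $B_{6R}$, and satisfies $|\na\phi|\le\frac2R\one_{\{|v-u|\in\cG\}}$.

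For $r\in\cG$, the function $W$ vanishes on at least half of $\Sigma_r$. The Poincar\'e inequality on the sphere gives, for a.e.\ such $r$,
\[
\int_{\Sigma_r}W^2\le C\int_{\Sigma_r}|(v-u)\times\na W|^2 .
\]
Integrating in $r$ and using \eqref{eq:Lambda}, we get
\[
\max_j\Lambda_j\int|\na\phi|^2W^2\le C\,m\int_{B_{6R}}\one_N|(v-u)\times\na w|^2 .
\]
Together with \eqref{eq:quad}, this implies
\begin{equation}\label{eq:loc}
\sum_j\Lambda_j\int|\pa_j(\phi W)|^2\,dv\le C_R(1+D).
\end{equation}

\subsection{Exclusion of concentration}\label{sec:noconc}
In the variables $y_j=\Lambda_j^{-1/2}v_j$, the Sobolev inequality gives
\[
(\Lambda_1\Lambda_2\Lambda_3)^{1/3}\|\phi W\|_{L^6}^2\le C\sum_j\Lambda_j\int|\pa_j(\phi W)|^2\,dv .
\]
On $Y$ we have $\phi W\ge\arsinh\sqrt K-\arsinh1\ge\frac14\log K$. By \eqref{eq:Lambda} and \eqref{eq:loc},
\begin{equation}\label{eq:upper}
(\det G)^{1/3}|Y|^{1/3}(\log K)^2\le C_R(1+D).
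\end{equation}

For the bound in the other direction, note that $f^2\le\psi\one_Ng$ on $Y$, and that
\[
\int\psi\one_Ng\,|G^{-1/2}(v-u)|^2\,dv=\tr(G^{-1}G)=3 .
\]
Also, $\int_{Y'}|y|^{-2}dy\le C|Y'|^{1/3}$ for every measurable $Y'\subset\R^3$. The Cauchy--Schwarz inequality and the substitution $y=G^{-1/2}(v-u)$ then give
\begin{equation}\label{eq:lower}
\Big(\int_Yf\Big)^2\le3\int_Y\frac{dv}{|G^{-1/2}(v-u)|^2}
\le C(\det G)^{1/2}\Big(\frac{|Y|}{(\det G)^{1/2}}\Big)^{1/3}=C(\det G)^{1/3}|Y|^{1/3}.
\end{equation}
Combining \eqref{eq:upper} with \eqref{eq:lower} and letting $N\to\infty$, we prove \eqref{eq:conc}.

It remains to prove \eqref{eq:H1}. The function $f_1=f\one_{B_R\cap\{f<K\}}$ satisfies $f_1\le K$, $\int f_1\ge\frac12$ and $f_1\le\psi\one_Ng$. Let $\eta=(8\pi KR^2)^{-1}$. The slab $\{|v_3-u_3|\le\eta\}$ meets $B_R$ in a set of volume at most $2\pi R^2\eta$, so $f_1$ has mass at least $\frac14$ outside this slab. Hence $\lambda_3\ge\eta^2/4$. Now \eqref{eq:H1} follows from \eqref{eq:quad} and \eqref{eq:Lambda} as $N\to\infty$. This completes the proof of Proposition \ref{prop:conc}. \qed

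\subsection{Proof of Theorem \ref{thm:coer}}
Replacing $f(v)$ by $f(v/\ell)$ multiplies $\rho$, $e$ and $D$ by $\ell^3$, $\ell^5$ and $\ell^{6+\g}$, respectively. The statement is invariant under this scaling, so we may assume $\rho=1$. If it fails, there are $f_n\in\cA$ with
\[
\int f_n=1,\qquad\int|v|^2f_n\le e_0:=\big((1+\delta)\kappa_0\big)^{-5/3},\qquad D(f_n)\to0 .
\]

The energy bound shows that $(f_n)$ is tight, and \eqref{eq:conc} shows that it is uniformly integrable. In particular there are $R_0$ and $K$ such that $\int_{B_{R_0}\cap\{f_n<K\}}f_n\ge\frac12$ for all large $n$. We apply \eqref{eq:H1} for each $R\ge R_0$ and use $w_n^2\le f_n$. It follows that $(w_n)$ is bounded in $H^1_{loc}$. Along a subsequence, $w_n\to w$ a.e.\ and weakly in $H^1_{loc}$. By Vitali's theorem and Fatou's lemma,
\[
f_n\to f=\sinh^2w\ \text{ in }L^1,\qquad\int f=1,\qquad\int|v|^2f\le e_0 .
\]
Since $\sqrt{g_n}\le f_n+\frac12$, we also have $\sqrt{g_n}\to\sqrt g$ in $L^1_{loc}$.

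Let $\varphi\in C_c^\infty(\R^6)$. Then $\int\varphi(v,v_*)\,z\sqrt{g_n(v_*)}\,dv_*$ converges uniformly in $v$, while $\na w_n$ converges weakly in $L^2_{loc}$. The same is true with the roles of $v$ and $v_*$ exchanged. Hence
\[
z\times\big(\sqrt{g_{n*}}\,\na w_n-\sqrt{g_n}\,\na w_{n*}\big)\longrightarrow z\times\big(\sqrt{g_*}\,\na w-\sqrt g\,\na w_*\big)
\]
in the sense of distributions. The left side tends to zero in $L^2_{loc}(\R^6)$, because $D(f_n)\to0$ and $|z|^\g$ is bounded below on bounded sets. Thus $f\in\cA$ satisfies \eqref{eq:zero}. Lemma \ref{lem:steady} now gives $1\le\kappa_0e_0^{3/5}=(1+\delta)^{-1}$, which is a contradiction. \qed

\section{Finite time blowup}\label{sec:blowup}

Denote $p=2+\g/3\in[1,2]$. By Theorem \ref{thm:coer}, for each $\eta>0$ and every $f\in\cA$,
\begin{equation}\label{eq:pointwise}
\rho\le(1+\eta)\kappa_0\,e^{3/5}+\big(D(f)/c_\eta\big)^{1/p}.
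\end{equation}

\subsection{The torus}\label{sec:torus}
In the variables of \eqref{eq:L1}, assumption \eqref{eq:super} reads $M\ge(1+\delta)\kappa_0E^{3/5}$. We apply \eqref{eq:pointwise} to $f(t,x,\cdot)$ with $\eta=\delta/2$ and integrate in $x$. The conservation laws and Jensen's inequality give
\[
M\le\Big(1+\frac\delta2\Big)\kappa_0E^{3/5}+\Big(\frac1{c_{\delta/2}}\int_{\T^3}D(f)\,dx\Big)^{1/p}.
\]
Therefore, for all $t<T_*$,
\begin{equation}\label{eq:Dtorus}
\int_{\T^3}D(f)\,dx\ge c_{\delta/2}\Big(\frac{\delta M}{2+2\delta}\Big)^p .
\end{equation}
On the other hand, \eqref{eq:legendre} with $\lambda=|v|^2/\theta$ and $\theta=E^{2/5}$ gives
\[
0\le S(t)\le E/\theta+\zeta(\tfrac52)(\pi\theta)^{3/2}\les E^{3/5}\les M .
\]
Inserting both bounds in \eqref{eq:H}, we obtain $T_*\le C_\delta\,\nu^{-1}M^{1-p}$. To return to \eqref{eq:L}, we replace $M$ by $\e M$ and $\nu^{-1}$ by $\e$. This proves the bound on $T_*$ in Theorem \ref{thm:torus}. The remaining assertions are proved in Section \ref{sec:Linf}.

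\begin{remark}\label{rem:weak}
The argument uses only the following properties: $f(t,x,\cdot)\in\cA$ for a.e.\ $(t,x)$, the mass is $M$, the kinetic energy is at most $E$, and \eqref{eq:H} holds with $\ge$ in place of $=$. For any $\g\in[-3,0]$, no $L^1$ solution with these properties exists beyond the time in Theorem \ref{thm:torus}. The same a priori bound holds for smooth solutions with a self-consistent repulsive Poisson field, provided that $E$ includes the field energy.
\end{remark}

\subsection{The whole space}
We pass to variables in which the gas does not spread. Consider
\[
q(t,x,v)=\frac1\Delta\Big(E|x-tv|^2-2J(x-tv)\cdot v+X|v|^2\Big).
\]
By the conservation laws, $\iint qf=2\Delta$ for all $t$. In each pair $(x_i,v_i)$, the form $q$ has determinant one. Completing the square in $v$, we can write
\[
q=|y|^2+|\xi|^2,\qquad y=\frac x\sigma,\qquad\xi=\sigma(v-\beta x),\qquad\sigma(t)^2=\frac{Et^2+2Jt+X}\Delta>0,
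\]
for some scalar $\beta(t)$. The map $(x,v)\mapsto(y,\xi)$ preserves volume. Let $F(t,y,\xi)=f(t,x,v)$, and let $\rho,e$ now denote the moments \eqref{eq:nota} of $F(t,y,\cdot)$. Using the translation invariance and the scaling of $D$, we get
\begin{equation}\label{eq:lens}
\int\rho\,dy=M,\qquad\int\big(|y|^2\rho+e\big)\,dy=2\Delta,\qquad\int D(f)\,dx=\sigma^{-(3+\g)}\int D(F)\,dy .
\end{equation}

Choose $\eta>0$ with $(1+\eta)^{5/3}=1+\delta$, and put $\kappa=(1+\eta)\kappa_0$. For $R>0$, we multiply \eqref{eq:pointwise} by $\lambda(y)=(R^2-|y|^2)_+$ and use Young's inequality
\[
\lambda\kappa e^{3/5}\le e+\tfrac25\big(\tfrac35\big)^{3/2}(\kappa\lambda)^{5/2}.
\]
Since $\int\lambda^{5/2}dy=\frac{5\pi^2}{64}R^8$ and $\lambda\ge R^2-|y|^2$, integration in $y$ and \eqref{eq:lens} give
\[
R^2M-\frac\Gamma4R^8-2\Delta\le R^2\int_{B_R}\big(D(F)/c_\eta\big)^{1/p}dy,\qquad\Gamma=\frac{\pi^2}8\Big(\frac35\Big)^{3/2}\kappa^{5/2}.
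\]
We take $R^6=M/\Gamma$. Then
\[
R^2M-\frac\Gamma4R^8=\frac34\Gamma^{-1/3}M^{4/3}=\frac{2\kappa_1M^{4/3}}{(1+\delta)^{1/2}},
\]
whereas \eqref{eq:super2} reads $2\Delta\le2\kappa_1M^{4/3}/(1+\delta)$. Hence $\int_{B_R}D(F)^{1/p}dy\gtrsim_\delta M$. Since $|B_R|\les M^{1/2}$, H\"older's inequality gives
\begin{equation}\label{eq:Dspace}
\int D(F)\,dy\gtrsim_\delta M^{(1+p)/2}.
\end{equation}

Finally, \eqref{eq:legendre} with $\lambda=q/\theta$ and $\theta=\Delta^{1/4}$ gives
\[
0\le S(t)\le2\Delta/\theta+\zeta(4)(\pi\theta)^3\les\Delta^{3/4}\les M .
\]
Combining this with \eqref{eq:H}, \eqref{eq:lens} and \eqref{eq:Dspace}, we establish
\[
\nu\int_0^{T_*}\sigma(t)^{-(3+\g)}\,dt\le C_\delta\,M^{(1-p)/2}.
\]
Since $\sigma(t)$ grows linearly and $0\le3+\g\le1$, this forces $T_*<\infty$. For $\g=-3$ we have $p=1$, and the bound becomes $T_*\le C_\delta\,\e$. Theorem \ref{thm:space} is proved. \qed

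\section{Blowup of the $L^\infty$ norm}\label{sec:Linf}

In this section $\Omega=\T^3$, $\g\in[-3,-2]$, $f_0\ge c_0e^{-\mu_0\ang v^2}$, and $T_*<\infty$. We show that a bounded solution could be continued past $T_*$. The argument adapts the regularity theory of the classical equation \cite{CSS,HS,GH1}.

Let $b=\na\cdot a=-2|z|^\g z$ and $c=-\na\cdot b$. Thus $c=2(3+\g)|z|^\g$ if $\g>-3$, and $c=8\pi\delta_0$ if $\g=-3$. Equation \eqref{eq:L1} can be written as
\begin{equation}\label{eq:nondiv}
\begin{aligned}
&\cL f:=\pa_tf+v\cdot\na_xf-A:\na_v^2f-B\cdot\na_vf=Pf,\\
&A=\nu\,a*(f+f^2),\qquad B=\nu\big(b*f^2-2f\,b*f\big),\qquad P=\nu(1+f)\,c*f\ge0,
\end{aligned}
\end{equation}
with convolutions in $v$. Each of the kernels $k=a,b,c$ is the sum of a finite measure and a bounded function. Therefore
\begin{equation}\label{eq:conv}
\|k*h\|_{L^\infty_v}\les\|\ang v^4h\|_{L^\infty_v},\qquad\|k*h\|_{L^2_v+L^\infty_v}\les\|\ang v^4h\|_{L^2_v}.
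\end{equation}

\subsection{Decay in the Coulomb case}\label{sec:barrier}
Suppose that $\g=-3$ and $f\le N$ on $[0,T_*)$, with $N\ge1$. We claim that $\ang v^4f$ is bounded. A continuation criterion of this kind for $\e=0$ is due to \cite{GH1}. Consider the barrier
\[
\varphi=2N\big(1+|v|^2/R^2\big)^{-2},\qquad R=R_0e^{\lambda t},
\]
with $R_0$ so large that $f_0<\varphi$. Since $f$ decays rapidly, if the inequality $f<\varphi$ fails then there is a first contact point. At that time $f\le\varphi$, so
\[
|A|\les\nu N^2R^2,\qquad|B|\les\nu N^2R,\qquad P\les\nu N^2 .
\]
Since $|\na^j\varphi|\les R^{-j}\varphi$, we get $\pa_tf\le C\nu N^2\varphi$ at the contact point. There we also have $\varphi=f\le N$, which gives $|v|^2/R^2\ge\sqrt2-1$ and hence $\pa_t\varphi\ge\lambda\varphi$. For $\lambda>C\nu N^2$ this contradicts $\pa_t(f-\varphi)\ge0$, and the claim follows.

It remains to rule out, for $\g\in[-3,-2]$, that $\ang v^4f$ is bounded on $[0,T_*)$. We assume this bound in the rest of the section.

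\subsection{Pointwise bounds and ellipticity}
We use two classes of functions on $[0,T_*)\times\T^3\times\R^3$. We write $U\in\cB$ if $\ang v^mU$ is bounded for every $m$. We write $U\in\cH$ if there is $\alpha>0$ such that $\ang v^mU$ has finite $C^\alpha_{t,x,v}$ norm for every $m$.

By \eqref{eq:conv}, the coefficients $A$, $\na_v\cdot A$, $B$, $P$ are bounded. For $U$ that is Schwartz on $[0,t]$, the maximum principle applied to $\ang v^mU$ gives
\begin{equation}\label{eq:max}
\|\ang v^mU(t)\|_{L^\infty}\le C_m\Big(\|\ang v^mU(0)\|_{L^\infty}+\int_0^t\|\ang v^m\cL U\|_{L^\infty}\,d\tau\Big),\qquad t<T_* .
\end{equation}
Gr\"onwall's inequality then shows $f\in\cB$.

Next, $\varphi=c_0\exp(-\mu_0e^{\lambda t}\ang v^2)$ satisfies $\cL\varphi\le0$ for large $\lambda$, while $\cL f\ge0$. Thus $f\ge\varphi$, and $f$ is bounded below on $[0,T_*)\times\T^3\times B_1$. We deduce
\begin{equation}\label{eq:ellip}
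A(t,x,v)\xi\cdot\xi=\nu\int|z|^\g|z\times\xi|^2g_*\,dv_*\asymp\ang v^\g\big(|\xi|^2+|v\times\xi|^2\big).
\end{equation}
For the lower bound, we restrict the integral to $v_*\in B_1$. For the upper bound, we split it at $|v_*|=|v|/2$ and use the rapid decay of $g$ in the outer region.

\subsection{H\"older and Schauder estimates}
We use two known results. Denote
\[
\cC_r=(-r^2,0]\times B_{r^3}\times B_r .
\]
Let $U$ be smooth in $\cC_1$, and suppose that $\Lambda^{-1}I\le A'\le\Lambda I$ and $|B'|\le\Lambda$. H\"older norms are Euclidean.
\begin{itemize}
\item[(H)] \cite{GIMV} If $\pa_tU+v\cdot\na_xU=\na_v\cdot(A'\na_vU)+B'\cdot\na_vU+h$ in $\cC_1$, then
\[
\|U\|_{C^\alpha(\cC_{1/2})}\le C\big(\|U\|_{L^\infty}+\|h\|_{L^\infty}\big),
\]
where $\alpha>0$ and $C$ depend only on $\Lambda$.
\item[(S)] \cite{HS,IM} If $\pa_tU+v\cdot\na_xU=A':\na_v^2U+B'\cdot\na_vU+h$ in $\cC_1$ and $\|(A',B')\|_{C^\alpha}\le\Lambda$, then
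\[
\|(\na_vU,\na_v^2U)\|_{C^{\alpha'}(\cC_{1/2})}\le C\big(\|U\|_{L^\infty}+\|h\|_{C^\alpha}\big),
\]
where $\alpha'>0$ and $C$ depend only on $\Lambda$ and $\alpha$.
\end{itemize}

\begin{lem}\label{lem:reg}
Let $U\in\cB$ be Schwartz on each $[0,t]$ with $t<T_*$. If $\cL U\in\cB$, then $U\in\cH$. If $\cL U\in\cH$ and $A,B$ have finite $C^\alpha$ norms for some $\alpha>0$, then $\na_vU,\na_v^2U\in\cH$.
\end{lem}

\begin{proof}
It suffices to work near points $(t_0,x_0,v_0)$ with $t_0\ge T_*/2$. We use the change of variables of \cite{CSS}. Define $\Theta>0$ by $\Theta^2=\ang{v_0}^\g(\ang{v_0}^2I-v_0\otimes v_0)$, so that $|\Theta|\le1$ and $|\Theta^{-1}|\le\ang{v_0}^{3/2}$. Set
\[
(t,x,v)=\big(t_0+r^2t',\ x_0+r^2t'v_0+r^3\Theta x',\ v_0+r\Theta v'\big),\qquad r=r_0\ang{v_0}^{-L},
\]
where $r_0^2=\min(1,T_*/2)$. The equation keeps its form, with $A$, $B$ and $\cL U$ replaced by $\Theta^{-1}A\Theta^{-1}$, $r\Theta^{-1}B$ and $r^2\cL U$.

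By \eqref{eq:ellip}, the new diffusion matrix is elliptic on $\cC_1$, uniformly in the base point. For large $L$ the new drift is uniformly bounded, also when the equation is written in divergence form. If $A$ and $B$ are H\"older continuous, a larger $L$ makes the H\"older norms of the new coefficients uniformly bounded as well. We apply (H) or (S). Returning to the original variables costs a fixed power of $\ang{v_0}$, which is absorbed by the rapid decay of $U$ and $\cL U$.
\end{proof}

\subsection{Conclusion}
Write $\pa^\beta$ for derivatives in $(x,v)$. We prove by induction on $k$ that
\begin{equation}\label{eq:ind}
\pa^\beta f,\ \na_v\pa^\beta f,\ \na_v^2\pa^\beta f\in\cH\qquad\text{for }|\beta|\le k .
\end{equation}
Since $Pf\in\cB$, Lemma \ref{lem:reg} gives $f\in\cH$. By \eqref{eq:conv}, the coefficients $A,B,P$ are then H\"older continuous and $Pf\in\cH$. The second part of the lemma gives \eqref{eq:ind} for $k=0$.

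Assume \eqref{eq:ind} for $k-1$ and let $|\beta|=k$. Then $\cL\pa^\beta f$ is a linear combination of derivatives of $f$ of order $k$, which come from the transport term, and of the terms
\[
\pa^\beta(Pf),\qquad\pa^{\beta'}A:\na_v^2\pa^{\beta-\beta'}f,\qquad\pa^{\beta'}B\cdot\na_v\pa^{\beta-\beta'}f,\qquad0\ne\beta'\le\beta .
\]
The factors $\na_v^j\pa^{\beta-\beta'}f$, $j=1,2$, belong to $\cH$ by the induction hypothesis. The other factors contain derivatives of $f$ of order at most $k$, and are linear in those of order $k$. Hence, for $m\ge4$,
\[
\|\ang v^m\cL\pa^\beta f\|_{L^\infty}\le C_m\Big(1+\sum_{|\beta''|=k}\|\ang v^m\pa^{\beta''}f\|_{L^\infty}\Big).
\]
By \eqref{eq:max} and Gr\"onwall's inequality, $\pa^\beta f$ and $\cL\pa^\beta f$ belong to $\cB$. Lemma \ref{lem:reg} gives $\pa^\beta f\in\cH$ for all $|\beta|=k$. It follows that $\cL\pa^\beta f\in\cH$, and the second part of the lemma completes the induction.

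In particular $\|\ang v^4f(t)\|_{H^{10}}$ is bounded on $[0,T_*)$, which contradicts Proposition \ref{prop:lwp}. Together with Sections \ref{sec:torus} and \ref{sec:barrier}, this proves Theorem \ref{thm:torus}. \qed

\appendix

\section{Local well-posedness}\label{app:lwp}

We use weighted energy estimates, as is done for the classical equation in \cite{HST}.

\begin{prop}\label{prop:lwp}
Let $\g\in[-3,-2]$, and let $f_0\ge0$ be a Schwartz function on $\Omega\times\R^3$. Then \eqref{eq:L1} has a unique nonnegative Schwartz solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\|\ang v^4f(t)\|_{H^{10}}\to\infty$ as $t\to T_*$.
\end{prop}

\begin{proof}
Let $\omega_m=\ang v^{4+m}$ if $\Omega=\T^3$, and $\omega_m=\ang v^4(1+|x|^2+|v|^2)^{m/2}$ if $\Omega=\R^3$. Denote
\[
\|f\|_{k,m}^2=\sum_{|\beta|\le k}\|\omega_m\pa^\beta f\|_{L^2}^2 .
\]
Given a Schwartz function $h\ge0$, consider the linear equation obtained from \eqref{eq:nondiv} by computing $A,B,P$ from $h$. For $k\ge10$, $m\ge0$ and $k'=\lfloor k/2\rfloor+5$, we claim that its solutions satisfy
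\begin{equation}\label{eq:energy}
\frac d{dt}\|f\|_{k,m}^2\le C_{k,m}\big(1+\|h\|_{k',0}\big)^4\Big(\|f\|_{k,m}^2+\|f\|_{k',m}^2\|h\|_{k,0}^2\Big).
\end{equation}
We apply $\pa^\beta$ with $|\beta|\le k$ and pair the result with $\omega_m^2U$, where $U=\pa^\beta f$. The transport term contributes at most $C\|f\|_{k,m}^2$. In the other terms, suppose that $j$ derivatives fall on the coefficient.

If $j\ge\lfloor k/2\rfloor+2$, then by \eqref{eq:conv} the differentiated coefficient is bounded in $L^2_x(L^2_v+L^\infty_v)$ by $C(1+\|h\|_{k',0})\|h\|_{k,0}$. At most $\lfloor k/2\rfloor+1$ derivatives fall on $f$. By Sobolev embedding, this factor times $\omega_m$ is bounded in $L^\infty_x(L^\infty_v\cap L^2_v)$ by $C\|f\|_{k',m}$.

If $j\le\lfloor k/2\rfloor+1$, the differentiated coefficient is bounded in $L^\infty$ by $C(1+\|h\|_{k',0})^2$. This suffices unless more than $k$ derivatives fall on $f$, which can happen in only three types of terms. For the first two, we integrate by parts:
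\[
\int\omega_m^2U\big(A:\na_v^2U+B\cdot\na_vU\big)=-\int\omega_m^2A\na_vU\cdot\na_vU+\frac12\int U^2\big(\na_v^2:(\omega_m^2A)-\na_v\cdot(\omega_m^2B)\big).
\]
The third type is $\pa A:H$, where $H=\na_v^2\pa^{\beta'}f$ and $|\beta'|=k-1$. Since $A\ge0$ and $H$ is symmetric, Oleinik's inequality \cite[Lemma 1.7.1]{OR} gives
\[
|\pa A:H|^2\le C\|A\|_{W^{2,\infty}}\tr(HAH)=C\|A\|_{W^{2,\infty}}\sum_lA\na_v\pa_{v_l}\pa^{\beta'}f\cdot\na_v\pa_{v_l}\pa^{\beta'}f .
\]
After summation over $\beta$, this term is absorbed by the negative terms above. This proves \eqref{eq:energy}.

The estimate is uniform if we add a small multiple of the Laplacian in $(x,v)$ to the equation. Hence the linear problem has a Schwartz solution, which is nonnegative by the maximum principle. Starting from $f^0=f_0$, let $f^{n+1}$ be the solution with $h=f^n$ and initial datum $f_0$.

By \eqref{eq:energy} with $(k,m)=(10,0)$, the norms $\|f^n\|_{10,0}$ are bounded on an interval $[0,T]$ that depends only on an upper bound for $\|f_0\|_{10,0}$. For $k=10$ and $m>0$, the estimate is linear in $\|f\|_{10,m}^2$. For $k\ge11$ we have $k'\le k-1$, so it is linear in the top order norms. By induction, all the norms $\|f^n\|_{k,m}$ are bounded on the same interval.

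Finally, the same integration by parts and \eqref{eq:conv} give
\[
\frac d{dt}\|f^{n+1}-f^n\|_{0,0}^2\le C\big(\|f^{n+1}-f^n\|_{0,0}^2+\|f^n-f^{n-1}\|_{0,0}^2\big).
\]
Thus $f^n$ converges to a Schwartz solution. The same estimate for the difference of two solutions gives uniqueness. The blowup criterion follows from the dependence of $T$ on $\|f_0\|_{10,0}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABDL} R. Alonso, V. Bagland, L. Desvillettes, and B. Lods. About the use of entropy production for the Landau--Fermi--Dirac equation. \emph{J. Stat. Phys.} 183, 2021.

\bibitem{BCGJVY} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, and J. Yang. Finite time singularities in the Landau equation with very hard potentials. arXiv:2602.05981, 2026.

\bibitem{BGS} J. Bedrossian, M. P. Gualdani, and S. Snelson. Non-existence of some approximately self-similar singularities for the Landau, Vlasov--Poisson--Landau, and Boltzmann equations. \emph{Trans. Amer. Math. Soc.} 375, 2022.

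\bibitem{CGN} F.-U. Caja-Lopez, M. P. Gualdani, and A. Nota. The Landau equation: well-posedness and singularities of homoenergetic solutions. arXiv:2611.05236, 2026.

\bibitem{CSS} S. Cameron, L. Silvestre, and S. Snelson. Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35, 2018.

\bibitem{CHR} J. A. Carrillo, K. Hopf, and J. L. Rodrigo. On the singularity formation and relaxation to equilibrium in 1D Fokker--Planck model with superlinear drift. \emph{Adv. Math.} 360, 2020.

\bibitem{CL} S. Chaturvedi and J. Luk. Linear stability of traveling Maxwellians for Landau equation with very soft potentials. arXiv:2608.18407, 2026.

\bibitem{Chen} J. Chen. Nearly self-similar blowup of the slightly perturbed homogeneous Landau equation with very soft potentials. arXiv:2311.11511, 2023.

\bibitem{Dan} P. Danielewicz. Nonrelativistic and relativistic Landau/Fokker--Planck equation for arbitrary statistics. \emph{Physica A} 100, 1980.

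\bibitem{Des} L. Desvillettes. Entropy dissipation estimates for the Landau equation in the Coulomb case and applications. \emph{J. Funct. Anal.} 269, 2015.

\bibitem{DV} L. Desvillettes and C. Villani. On the spatially homogeneous Landau equation for hard potentials. II. $H$-theorem and applications. \emph{Comm. Partial Differential Equations} 25, 2000.

\bibitem{EV1} M. Escobedo and J. J. L. Vel\'azquez. Finite time blow-up and condensation for the bosonic Nordheim equation. \emph{Invent. Math.} 200, 2015.

\bibitem{EV2} M. Escobedo and J. J. L. Vel\'azquez. On the blow up and condensation of supercritical solutions of the Nordheim equation for bosons. \emph{Comm. Math. Phys.} 330, 2014.

\bibitem{GH1} W. Golding and C. Henderson. On hydrodynamic implosions and the Landau--Coulomb equation. Preprint, 2025.

\bibitem{GH2} W. Golding and C. Henderson. Global smooth solutions to the inhomogeneous Landau--Fermi--Dirac equation. arXiv:2608.31071, 2026.

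\bibitem{GHS} W. Golding, C. Henderson, and L. Silvestre. Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations. arXiv:2605.20426, 2026.

\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot, and A. F. Vasseur. Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 19, 2019.

\bibitem{GS} N. Guillen and L. Silvestre. The Landau equation does not blow up. \emph{Acta Math.} 234, 2025.

\bibitem{HS} C. Henderson and S. Snelson. $C^\infty$ smoothing for weak solutions of the inhomogeneous Landau equation. \emph{Arch. Ration. Mech. Anal.} 236, 2020.

\bibitem{HST} C. Henderson, S. Snelson, and A. Tarfulea. Local existence, lower mass bounds, and a new continuation criterion for the Landau equation. \emph{J. Differential Equations} 266, 2019.

\bibitem{Hopf} K. Hopf. Singularities in $L^1$-supercritical Fokker--Planck equations: a qualitative analysis. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 41, 2024.

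\bibitem{IM} C. Imbert and C. Mouhot. The Schauder estimate in kinetic theory with application to a toy nonlinear model. \emph{Ann. H. Lebesgue} 4, 2021.

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang, and K. Zhou. On blow-up for the cut-off Boltzmann equation with very hard potentials. arXiv:2611.02970, 2026.

\bibitem{Lem} M. Lemou. Linearized quantum and relativistic Fokker--Planck--Landau equations. \emph{Math. Methods Appl. Sci.} 23, 2000.

\bibitem{LPT} D. G. Levkov, A. G. Panin, and I. I. Tkachev. Gravitational Bose--Einstein condensation in the kinetic regime. \emph{Phys. Rev. Lett.} 121, 151301, 2018.

\bibitem{Li} X. Li. Leafwise thermalization near vacuum for the inhomogeneous Landau equation with very soft and Coulomb potentials. arXiv:2611.18962, 2026.

\bibitem{Lu} X. Lu. The Boltzmann equation for Bose--Einstein particles: condensation in finite time. \emph{J. Stat. Phys.} 150, 2013.

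\bibitem{OR} O. A. Oleinik and E. V. Radkevich. \emph{Second order equations with nonnegative characteristic form}. Plenum Press, 1973.

\bibitem{Sil} L. Silvestre. Regularity estimates and open problems in kinetic equations. arXiv:2204.06401, 2022.

\bibitem{Tos} G. Toscani. Finite time blow up in Kaniadakis--Quarati model of Bose--Einstein particles. \emph{Comm. Partial Differential Equations} 37, 2012.

\end{thebibliography}

\end{document}
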